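\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{theorem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
{\theorembodyfont{\rm}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
}

\def\ra{\rightarrow}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cW{{\mathcal W}}
\def\cZ{{\mathcal Z}}
\def\alb{{\rm alb}}
\def\End{{\rm End}}
\def\NS{{\rm NS}}
\def\rk{{\rm rk}\,}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\def\eps{\varepsilon}
\newenvironment{pf}{\noindent{\em Proof.}}{\hfill $\square$\medskip}

\title{Abelian fourfolds containing\\ nonfibered lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

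\begin{document}

\maketitle

\section{Introduction}

Let $A$ be a complex abelian variety of dimension $2n$ and $\omega$ a
symplectic form on $A$, that is, a nondegenerate holomorphic 2-form.
An irreducible subvariety $X\subset A$ of dimension $n$ is
{\em lagrangian} if $\omega$ vanishes on its smooth locus.
Following Bogomolov and Tschinkel \cite{BT}, we call $X$ {\em fibered}
if it has a dominant rational map to a smooth curve of genus $\ge 2$.
We call $X$ {\em linear} if it is a translate of an abelian subvariety.
The irregularity of $X$ will mean that of a resolution.

Linear subvarieties and products of curves are the obvious sources of
lagrangian subvarieties. The main theorem of \cite{BT} shows that there
are others: for suitable abelian surfaces $B$, the fourfold $B\times B$
contains an infinite series of nonfibered nonlinear lagrangian surfaces.
This leads to the following

\begin{prob}\label{prob}
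Determine all abelian fourfolds which contain a nonfibered nonlinear
lagrangian surface.
\end{prob}

Further examples were found by Bastianelli, Pirola and Stoppino \cite{BPS}
and by Grossi and Moretti \cite{GM}, in squares of abelian surfaces with
polarizations of type $(1,2)$ and $(1,6)$. Schoen (\cite{Sch}, see also
\cite{CMR}) constructed a four-dimensional family of examples in fourfolds
of Weil type for the field $\Q(\sqrt{-3})$. As far as we know, this has been
the only source of examples in simple abelian varieties. Amerik and Campana
\cite{AC} ask which powers of simple abelian varieties contain lagrangian
subvarieties.

We solve Problem~\ref{prob}. Recall that a fourfold $A$ is of
{\em Weil type with discriminant 1} if it has an imaginary quadratic field
$F\subset\End(A)_\Q$ and a compatible polarization whose hermitian form on
$H_1(A,\Q)\simeq F^4$ has signature $(2,2)$ and determinant a norm from $F$.
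For each $F$ these fourfolds depend on four moduli, and the very general one
is simple. The answer (Theorem~\ref{thm:main}) is:

\begin{quote}
{\em An abelian fourfold contains a nonfibered nonlinear lagrangian surface
if and only if it is of Weil type with discriminant 1. It then contains
such surfaces of arbitrarily large irregularity.}
\end{quote}

No genericity is assumed, and $F$ is arbitrary. We also determine which forms
$\omega$ occur, except for one class of forms on fourfolds with quaternionic
multiplication, which we cannot decide (Theorem~\ref{thm:pairs}).
In higher dimensions we have no classification. We do show that for every
abelian surface $B$ and every $n\ge 2$ the variety $B^n$ contains nonfibered
subvarieties which are lagrangian for exactly one form, up to scalars
(Theorem~\ref{thm:powers}).

The existence proof has two independent parts. In one, we show that on a
generically finite cover of a Weil fourfold with discriminant 1, a symplectic
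form becomes the sum of two forms pulled back from a K3 surface. This rests on
the work of Floccari and Fu \cite{FF}, who found these fourfolds in the singular
loci of O'Grady's sixfolds. We compare divisors on the sixfold by intersecting
them, an idea used for zero-cycles by Charles, Mongardi and Pacienza \cite{CMP}.

Curves on the K3 surface then give lagrangian surfaces, but by construction
these are dominated by fibered ones. The other part removes the fibrations.
We combine thirteen lagrangian subvarieties by means of a quadratic identity
with tetrahedral symmetry. The symmetry moves every fibration of the resulting
variety, so none of them descends to its image in $A$.

The converse is proved with Clifford algebras. Their role in the second
cohomology of complex tori is known from the work of Lombardo \cite{Lo},
Soldatenkov and Verbitsky \cite{SV} and Voisin \cite{Vo2}.

\section{Preliminaries}
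\label{sect:prelim}

In this section $A$ is a fourfold and $V=H_1(A,\Q)$. We regard elements of
$H^2(A,\Q)$ as skew maps $V\ra V^*$. As in \cite{BT}, the {\em rational envelope}
$L(\omega)$ is the smallest subspace of $H^2(A,\Q)$ whose complexification
contains $\omega$.

A {\em Clifford space} is a subspace $T\subset H^2(A,\Q)$ with a nondegenerate
quadratic form $q$ and a linear map $t\mapsto\bar t\in{\rm Hom}(V^*,V)$ such that
$\bar t\,t=q(t)$ (compare the $k$-symplectic structures of \cite{SV}).
Let $s,t_1,\dots,t_k$ be an orthogonal basis, and scale $q$ so that $q(s)=1$.
The endomorphisms $e_j=s^{-1}t_j$ are self-adjoint for $s$, they anticommute,
and $e_j^2=-q(t_j)$. Conversely, anticommuting self-adjoint endomorphisms with
nonzero scalar squares define a Clifford space $\langle s,se_1,\dots,se_k\rangle$.

We call $\omega$ {\em admissible} if $L(\omega)$ is a Clifford space of signature
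$(2,r-2)$, where $r=\dim L(\omega)$, and $q(\re\omega)>0$.

\begin{lemm}\label{lemm:unique}
Let $X\subset A$ be a nonfibered nonlinear lagrangian surface. Then every
holomorphic 2-form on $A$ vanishing on $X$ is a multiple of $\omega$.
\end{lemm}

\begin{pf}
Otherwise a pencil of forms vanishes on $X$, and it contains a nonzero
decomposable form $\alpha\wedge\beta$. If $\alpha$ and $\beta$ remain linearly
independent on $X$, then $X$ is fibered by the Castelnuovo--de Franchis theorem.
If they do not, then $X$ lies in a translate of an abelian threefold.
The kernel of $\omega$ on this threefold is a line contained in all tangent
planes of $X$. So $X$ is stable under a nonzero abelian subvariety.
Since $X$ is nonlinear, the quotient is a curve of geometric genus $\ge 2$,
a contradiction.
\end{pf}

\begin{prop}\label{prop:necessary}
If $(A,\omega)$ contains a nonfibered nonlinear lagrangian surface $X$,
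then $\omega$ is admissible.
\end{prop}

\begin{pf}
Let $N\subset H^2(A,\Q)$ be the kernel of multiplication by $[X]$.
It is a Hodge substructure. A form $\eta\in N^{2,0}$ satisfies
$\int_X\eta\wedge\bar\eta=0$, so $N^{2,0}=\C\omega$ by Lemma~\ref{lemm:unique}.

Put $s=\re\omega$. For a real $t\in N^{1,1}$ the endomorphism $J=s^{-1}t$ of the
complex vector space $V_\R$ is antilinear. The class $[X]$ has middle degree and
is killed by $s$. Hence it is also killed by contraction with $s^{-1}$.
The double commutator of this contraction with multiplication by $t$ is
multiplication by $\pm 2ts^{-1}t$. Therefore $ts^{-1}t=sJ^2$ lies in $N_\R$.
It has type $(2,0)+(0,2)$, so $J^2$ is a complex scalar. This scalar commutes
with $J$ and is therefore real.

Every $u\in N_\R$ can be written as $s(z+J)$, with $z\in\C$ and $J$ as above. Put
$$
q(u)=|z|^2-J^2,\qquad \bar u=(\bar z-J)s^{-1}.
$$
Then $\bar u\,u=q(u)$. The real determinant of $z+J$ is $q(u)^4$, and $\det u$ is a
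rational polynomial on $N$. So after multiplying by a positive constant we may
assume that $q$, and hence $u\mapsto\bar u$, is rational.

The space $L(\omega)$ is a Hodge substructure of $N$, because its complexification
contains $N^{2,0}$ and $N^{0,2}$. The radical of $q$ on $L(\omega)$ is rational of
type $(1,1)$. It has a Hodge complement, so it is zero by minimality of $L(\omega)$.

It remains to exclude $J^2<0$. Suppose that $J^2=-1$, and let $U$ be a tangent plane
of $X$. The space $U\cap JU$ is quaternionic, so either $JU=U$ or $V_\R=U\oplus JU$.
The planes $U$ and $JU$ are orthogonal for the nondegenerate hermitian form
associated with $t$, and $J$ preserves the lengths $t(v,iv)$. Thus $t|_U=0$ in the
first case. In the second case $t|_U$ is nondegenerate, with half the signature of $t$.
So $t^2$ does not change sign on $X$. Since $\int_Xt^2=0$, we have $JU=U$ everywhere.
The Gauss map of $X$ is then holomorphic and antiholomorphic, hence constant.
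This makes $X$ linear, a contradiction.
\end{pf}

We call an admissible form {\em extendable} if $(L(\omega),q)$ is contained in a
Clifford space of signature $(3,4)$.

\begin{lemm}\label{lemm:extend}
Suppose that $\omega$ is admissible but not extendable. Then $\dim L(\omega)=5$,
and $A$ carries another symplectic form which is extendable. Moreover, either
$\End(A)_\Q$ contains an indefinite quaternion division algebra over $\Q$,
or $(A,\omega)$ is isogenous to
$(B^2,\,a_1{\rm pr}_1^*\omega_B+a_2{\rm pr}_2^*\omega_B)$
for an abelian surface $(B,\omega_B)$ and some $a_1,a_2\in\Q^*$.
\end{lemm}

\begin{pf}
Choose $s,e_1,\dots,e_{r-1}$ for $L(\omega)$ with $q(s)=1$, $e_1^2<0$ and $e_j^2>0$
for $j\ge2$. Extending means enlarging the $e_j$ to six endomorphisms, exactly two
of which have negative square.

If $r=2$, then $s$ is the trace of a symplectic form over the field $\Q(e_1)$.
Let $e_2$ be the conjugation with respect to a symplectic basis. It is self-adjoint,
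anticommutes with $e_1$, and has square 1. So in all cases we have $e_1$ and $e_2$.

They generate a quaternion algebra which is split over $\R$, and on which the adjoint
involution of $s$ is orthogonal. Its commutant $M\subset\End(V)$ is therefore a central
simple algebra of degree 4, split over $\R$, with a symplectic involution.
We use the usual description of the isomorphism ${\rm Sp}_4={\rm Spin}_5$.
The self-adjoint elements of trace zero in $M$ form a space $P$ of dimension 5, on
which $a\mapsto a^2$ is a quadratic form of signature $(3,2)$. The skew elements form
$\Lambda^2P$, where $a\wedge b=ab$ for $a\perp b$. A skew element $m$ has scalar square
exactly when $m\wedge m=0$, and $(ab)^2=-a^2b^2$ for $a\perp b$.

For $j\ge3$ we have $e_j=e_1e_2m_j$ with $m_j\in M$ skew. Since $(e_1e_2)^2>0$, the
$m_j$ span a space $R$ of decomposable bivectors on which $m^2$ is positive definite.
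A linear space of decomposable bivectors either lies in some $a\wedge P$ or is the
exterior square of a 3-dimensional space. The latter is impossible, since $a^2b^2$,
$b^2c^2$ and $a^2c^2$ cannot all be negative. So $R\subset a\wedge P$.

If $a^2<0$, then $a^\perp$ has signature $(3,1)$, and the elements $e_1$, $e_2$ and
$e_1e_2ab$, for $b\in a^\perp$, give an extension. If $\dim R\le1$, we can choose $a$
with $a^2<0$. Hence $\dim R\ge2$ and $a^2\ge0$. In fact $a^2>0$, since for $a^2=0$ the
form $m^2$ has rank 1 on $a\wedge P$. Now $R=aP'$, where $P'$ is a negative definite
subspace of $a^\perp$, and $a^\perp$ has signature $(2,2)$. Thus $\dim P'=2$ and $r=5$.

Let $c_1,c_2$ be an orthogonal basis of $\langle a,P'\rangle^\perp$; both have positive
square. They commute with $e_1,\dots,e_4$, hence with the complex structure
$-(\re\omega)^{-1}\im\omega$. So they generate an indefinite quaternion algebra
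$\cD\subset\End(A)_\Q$. The six endomorphisms
$$
e_1,\ e_2,\ e_3,\ e_4,\ e_1e_2a,\ e_1e_2ac_2
$$
anticommute and are self-adjoint for $sc_1$. Only the first and the last have negative
square. Hence the form $\omega c_1$, whose envelope is $L(\omega)c_1$, is extendable.

Finally, suppose that $\cD$ is a matrix algebra. Then $V=H_1(B,\Q)\otimes\Q^2$ for an
abelian surface $B$. The adjoint involution on $\cD$ is orthogonal, so it comes from a
quadratic form $Q$ on $\Q^2$. Since $c_1,c_2$ are self-adjoint for $\omega$, we get
$\omega=\omega_B\otimes Q$. It remains to diagonalize $Q$.
\end{pf}

\begin{lemm}\label{lemm:conjugate}
Any two Clifford spaces of signature $(3,4)$ in $\Lambda^2V^*$ are conjugate under
${\rm GL}(V)$, up to a positive rescaling of their quadratic forms.
\end{lemm}

\begin{pf}
The even Clifford algebra of such a space $H$ acts on $V$ through the elements $\bar t\,t'$.
It is central simple of degree 8, so it equals $\End(V)$. A rational quadratic form of odd
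rank is determined up to a positive factor by its signature and its even Clifford algebra
(Hasse--Minkowski). So the two spaces are similar. By the Skolem--Noether theorem their spin
groups are conjugate in ${\rm GL}(V)$. The space $H$ is stable under its spin group, and
$\Lambda^2V^*$ is the sum of irreducible representations of dimensions 7 and 21.
Thus the group determines $H$, and it determines $q$ up to a factor.
\end{pf}

\section{Construction}
\label{sect:construction}

Now let $(A,\omega)$ have dimension $2n\ge4$, and put $W=H^0(A,\Omega^1)$.
A {\em splitting} of $\omega$ consists of a generically finite dominant map $\Gamma\ra A$,
with $\Gamma$ irreducible, rational maps $x_i:\Gamma\dashrightarrow S_i$ to surfaces, and
rational 2-forms $\sigma_i$ on $S_i$, such that on $\Gamma$
$$
\omega=x_1^*\sigma_1+\dots+x_n^*\sigma_n .
$$
At a general point $\gamma\in\Gamma$ the cotangent space $W$ is then the direct sum of the
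planes $V_i(\gamma)$ pulled back from the $S_i$. If some $V_i(\gamma)$ is independent of
$\gamma$, we call it a {\em constant plane} of the splitting.

\begin{exam}\label{exam:powers}
Let $A=B^n$, with $B$ an abelian surface, and let $\omega=Q\otimes\omega_B$ for a nondegenerate
quadratic form $Q$ on $\Q^n$. Every orthogonal basis of $Q$ gives a splitting with $\Gamma=A$,
in which the $x_i:A\ra B$ are integral multiples of the coordinates. If two bases have no
proportional vectors, their splittings have no common constant plane.
\end{exam}

We start with two splittings, possibly equal, which have {\em no common constant plane}.
We may define both on the same $\Gamma$, and assume that $\Gamma$ is a normal finite Galois
cover of $A$. Let $\Pi$ be the subgroup of the Galois group generated by the elements which fix
a divisor pointwise. By purity, $A'=\Gamma/\Pi$ is an abelian variety isogenous to $A$.
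Denote by $\pi:\Gamma\ra A'$ the quotient map. Using Stein factorization, we also assume that
the $S_i$ are smooth and projective and that the general fibers of the $x_i$ are irreducible.

Consider the following linear forms in seven variables $w_0,\dots,w_3,p_1,p_2,p_3$:
$$
\begin{array}{lll}
\cL_1: & w_0\pm w_1\pm w_2\pm w_3 & \mbox{(an even number of minus signs)},\\
\cL_2: & p_k\pm w_k & (k=1,2,3),\\
\cL_3: & p_k'=3p_k-2(p_1+p_2+p_3) & (k=1,2,3).
\end{array}
$$
Their union $\cL$ has 13 elements, and
\begin{equation}\label{eq:squares}
w_0^2=\frac14\sum_{\ell\in\cL_1}\ell^2-\frac12\sum_{\ell\in\cL_2}\ell^2
+\frac19\sum_{\ell\in\cL_3}\ell^2 .
\end{equation}
Let $G$ be the tetrahedral group, generated by the cyclic permutations of the indices $1,2,3$
and by the even sign changes of $w_1,w_2,w_3$. It fixes $w_0$, and its orbits on $\cL$ are
$\cL_1,\cL_2,\cL_3$. Each linear form defines a homomorphism $(A')^7\ra A'$. Put
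$$
\Lambda=\{(y,(\gamma_\ell))\in (A')^7\times\Gamma^{\cL}\ :\
\pi(\gamma_\ell)=\ell(y)\ \mbox{ for all }\ell\in\cL\}.
$$
This variety is irreducible (Lemma~\ref{lemm:irreducible}) of dimension $14n$.
Both $G$ and $\Pi^{\cL}$ act on it. The form $w_0$, followed by the isogeny $A'\ra A$,
gives a $G$-invariant map $\mu:\Lambda\ra A$.

Let $J=\cL\times\{1,\dots,n\}$ and $m=|J|=13n$. For $j=(\ell,i)$ let
$x_j:\Lambda\dashrightarrow S_j$ be the map $x_i(\gamma_\ell)$. Here we use the first splitting
for $\ell\in\cL_1$ and the second for the other $\ell$. The group $G$ permutes the $x_j$ and
has no fixed point in $J$. The form $\ell^*\omega$ depends linearly on $\ell^2$.
So (\ref{eq:squares}) gives
\begin{equation}\label{eq:forms}
\mu^*\omega=\sum_{j\in J}c_j\,x_j^*\sigma_j,\qquad c_j\in\Q^* .
\end{equation}
Let $V_j=\ell\otimes V_i(\gamma_\ell)$ be the plane pulled back from $S_j$ in the cotangent
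space $\C^7\otimes W$ of $\Lambda$.

Choose a smooth dense $G$-stable open set $\Lambda^0\subset\Lambda$, \'etale over $(A')^7$,
with the following properties: the $x_j$ are submersions; the forms $x_j^*\sigma_j$ are regular
and nowhere zero; and the points $x_j(\lambda)$, for $j$ in one $G$-orbit, are distinct.

Fix an integer $k\ge2$. For each $G$-orbit in $J$ choose a very ample linear system on the
corresponding surface. We require that it separate 1-jets at any $km$ points, and that its adjoint
system separate any $m$ points. Let $\cB$ be the space of collections $C$ of smooth curves in these
systems, {\em one curve for each orbit}. We write $C_j$ for the curve attached to the orbit of $j$.
If $x_j(\lambda)\in C_j$, let $\xi_j\in V_j$ be the pullback of a nonzero conormal vector of $C_j$.

Define $\cZ\subset\Lambda^0\times\cB$ by the equations $x_j(\lambda)\in C_j$, for $j\in J$,
and by the open conditions
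\begin{equation}\label{eq:transversal}
\dim\Big(V_j+V_{j'}+\sum_{h\in J}\C\,\xi_h\Big)=m+2\qquad\mbox{for all } j\ne j'.
\end{equation}
These conditions imply that the $\xi_h$ are independent. Hence $\cZ$ is smooth over $\cB$, with
$G$-stable fibers $Z_C$ of dimension $n$. They also say that all the maps
$$
(x_j,x_{j'}):Z_C\ra C_j\times C_{j'},\qquad j\neq j',
$$
are submersions. We will see that $Z_C$ is nonempty and irreducible for general $C$.
Let $X_C\subset A$ be the closure of $\mu(Z_C)$.

\begin{lemm}\label{lemm:lagrangian}
The map $\mu:Z_C\ra A$ is an immersion, and $\omega$ vanishes on $X_C$.
\end{lemm}

\begin{pf}
The vanishing follows from (\ref{eq:forms}). Let $v$ be a tangent vector of $Z_C$ with $d\mu(v)=0$.
Contract (\ref{eq:forms}) with $v$. Since $dx_j(v)$ is tangent to $C_j$, the $j$-th term becomes a
multiple of $\xi_j$. The $\xi_j$ are independent, so every term is zero. Thus $dx_j(v)=0$ for all $j$.
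The $V_j$ span the cotangent space, so $v=0$.
\end{pf}

The variety $Z_C$ is fibered over each $C_j$. We will show that none of its fibrations is
$G$-invariant, and then construct splittings on Weil fourfolds.

\section{Details and proofs}

\subsection{Linear forms}

For a subset $I$ of the 14-element set $\cL\cup\{w_0\}$ put $\eps(I)=2\,\rk I-|I|$.

\begin{lemm}\label{lemm:code}
Any four of the 14 forms are independent. We have $\eps(I)=1$ if $|I|=1$ or $13$,
and $\eps(I)\ge2$ if $2\le|I|\le12$.
\end{lemm}

\begin{pf}
The {\em weight} of a nonzero point $(w_0,w,p)\in\C\times\C^3\times\C^3$ will be the number of
forms which do not vanish at it. Write $|v|$ for the number of nonzero coordinates of a vector $v$.
The map $p\mapsto p'$ is three times an involution, and $|p|=1$ implies $|p'|=3$.
So $|p|+|p'|\ge4$ for $p\ne0$. Also, if $w\ne0$, then at least two forms in $\cL_1\cup\{w_0\}$
are nonzero. There are three cases.
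\begin{itemize}
\item If $w\ne0$ and $p\ne0$, the weight is at least $2+|p|+|p'|\ge6$.
\item If $w=0$, the weight is $5|w_0|+2|p|+|p'|\ge 5$. Equality holds only on the $w_0$-axis
and on the three $p_k$-axes.
\item If $w\ne0$ and $p=0$, then $\cL_2$ contributes $2|w|$. For $|w|\ge2$ the weight is at least 6.
If only $w_k$ is nonzero among $w_1,w_2,w_3$, the weight is at least 5, with equality only for
$w_0=\pm w_k$.
\end{itemize}
So every weight is at least 5, and exactly ten points have weight 5, up to scalars.

By (\ref{eq:squares}), the image of $\C^7$ in $\C^{14}$ is its own orthogonal complement for a
nondegenerate diagonal form. Thus linear relations among the forms correspond to points of $\C^7$,
with the same supports. In particular any four forms are independent. Relations supported on the
complement $I^c$ correspond to points where $I$ vanishes. This gives $|I^c|-\rk I^c=7-\rk I$,
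that is, $\eps(I^c)=\eps(I)$.

So we may assume $|I|\le7$. The bound $\rk I\ge\min(|I|,4)$ settles all cases except $|I|=7$,
$\rk I=4$. In that case each of the 21 five-element subsets of $I$ would support a relation,
while there are only ten such relations.
\end{pf}

\subsection{Coverings}

Let $\Delta\subset A'$ be the branch divisor of $\pi$. The variety $\Gamma$ is smooth over the
complement of the singular locus of $\Delta$. We write $\Gamma_\ell$ and $\Pi_\ell$ for the factors
with index $\ell$.

\begin{lemm}\label{lemm:irreducible}
The variety $\Lambda$ and the fibers of $\Lambda\ra\Gamma_\ell$ are irreducible.
Consequently the general fibers of each $x_j$ are irreducible.
\end{lemm}

\begin{pf}
The group $\Pi^\cL$ permutes the components of $\Lambda$ transitively. Let $g\in\Pi_\ell$ fix a prime
divisor $R\subset\Gamma_\ell$ pointwise. Each component maps onto $\Gamma_\ell$, so it contains a
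divisor lying over $R$. The forms in $\cL$ are pairwise independent, so the divisors $\ell^{-1}(\Delta)$
have no common components. A general point of our divisor is therefore a smooth point of $\Lambda$.
It is fixed by $g$, so $g$ preserves the component. Such elements generate $\Pi^\cL$, and hence
$\Lambda$ is irreducible.

Each $\ell$ is primitive, so its fibers are copies of $(A')^6$. The other twelve forms are pairwise
independent on them, by Lemma~\ref{lemm:code}. The same argument applies to the fibers of
$\Lambda\ra\Gamma_\ell$.
\end{pf}

\begin{lemm}\label{lemm:ranks}
At a general point of $\Lambda$, every $J'\subset J$ with $|J'|\ge2$ satisfies
$$
\dim\sum_{j\in J'}V_j\ge|J'|+2 .
$$
\end{lemm}

\begin{pf}
Let $k_\ell$ be the number of elements of $J'$ over $\ell$, and put $I_s=\{\ell:k_\ell\ge s\}$.
The sum in question is $\sum_\ell\ell\otimes U_\ell$, where $\dim U_\ell=2k_\ell$.
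Choose a basis among the forms which contains a basis of the span of each $I_s$.
The summands indexed by this basis are independent. Their total dimension is
$$
2\sum_{s\ge1}\rk I_s=|J'|+\sum_{s\ge1}\eps(I_s).
$$
By Lemma~\ref{lemm:code} we are done, unless all $k_\ell=1$.

Suppose that all $k_\ell=1$ and that the sum has dimension 14. It is then the direct sum of the
$b\otimes U_b$, for $b$ in the basis. So each $\ell$ is a combination of those $b$ for which $U_b=U_\ell$.
Partition $\cL$ according to the value of $U_\ell$. The ranks of the parts add up to 7, so their values
of $\eps$ add up to 1. Hence there is one part, and all the $U_\ell$ are equal.
Take $\ell\in\cL_1$ and $\ell'\in\cL_2$. The pair $(\gamma_\ell,\gamma_{\ell'})$ is a general point of
$\Gamma\times\Gamma$. Thus $U_\ell=U_{\ell'}$ is a constant plane of both splittings, contrary to our
assumption.
\end{pf}

We will use Rado's theorem \cite{Ra}: finitely many subspaces of a vector space admit linearly independent
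representatives if and only if any $d$ of them span a space of dimension at least $d$, for all $d$.

\begin{lemm}\label{lemm:Z}
For general $C$, the variety $Z_C$ is nonempty and irreducible.
\end{lemm}

\begin{pf}
The curves through the points $x_j(\lambda)$ can have arbitrary tangent lines there. Apply Rado's theorem
to the list of all the $V_h$, with $V_j$ and $V_{j'}$ taken twice. By Lemma~\ref{lemm:ranks}, condition
(\ref{eq:transversal}) holds for general $\lambda$ and general tangent lines. So $\cZ$ is nonempty.
Being smooth over $\cB$, it dominates $\cB$.

For $j,j'$ in the same $G$-orbit, possibly equal, let $\Theta_{jj'}\subset\cZ\times_\cB\cZ$ be the locus
$x_j(\lambda)=x_{j'}(\lambda')$. In each fiber it is the preimage of the diagonal of $C_j\times C_j$ under
a submersion, hence a divisor. Distinct points impose independent conditions on the curves. Therefore
the complement of all the $\Theta_{jj'}$ is open in a product of projective bundles over an open subset
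of $\Lambda^0\times\Lambda^0$. So $\cZ\times_\cB\cZ$ is irreducible, and the general fiber of $\cZ\ra\cB$
is irreducible as well.
\end{pf}

\subsection{1-forms}

In this subsection and the next, $H^1$ and $H^{1,0}$ of a variety refer to a smooth projective model.
Let $N_\ell$ be the space of holomorphic 1-forms on $\Lambda$ which are pulled back from $\Gamma_\ell$
and have average zero under $\Pi_\ell$.

\begin{lemm}\label{lemm:forms}
We have $H^{1,0}(\Lambda)=H^{1,0}((A')^7)\oplus\bigoplus_{\ell\in\cL}N_\ell$.
\end{lemm}

\begin{pf}
Let $g\in\Pi_\ell$ fix a divisor of $\Gamma_\ell$ pointwise, and let $\gamma_0$ be a smooth point of
$\Gamma_\ell$ on this divisor. Consider the rational map
$$
\phi(\lambda)=\alb(g\lambda)-\alb(\lambda)
$$
to the Albanese variety of $\Lambda$. It is regular at all smooth points of $\Lambda$.
We claim that it factors through $\Gamma_\ell$.

View $\Lambda$ as the cover of $\Gamma_\ell\times(A')^6$ defined by the other twelve forms.
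Remove from the base the points where one of these forms takes a value in the singular locus of $\Delta$,
and those where two of them take values in $\Delta$. Any three forms are independent. So the removed set
has codimension $\ge2$ in each $\{\gamma\}\times(A')^6$, and the remaining part of $\Lambda$ is smooth over
$\Gamma_\ell$.

A general complete intersection curve $K\subset(A')^6$ misses the removed set for $\gamma=\gamma_0$,
and hence for $\gamma$ near $\gamma_0$. The preimages of $\{\gamma\}\times K$ form a proper family of
curves in the smooth locus of $\Lambda$. For $\gamma=\gamma_0$ the curve is fixed pointwise by $g$, so
$\phi$ vanishes on it. The nearby curves are mapped into a small ball, hence $\phi$ is locally constant
on them. Varying $K$ slightly, we see that $d\phi$ kills an open set of vectors tangent to the fibers of
$\Lambda\ra\Gamma_\ell$. These fibers are irreducible, and the claim follows.

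Thus $g^*\alpha-\alpha$ comes from $\Gamma_\ell$ for every $\alpha\in H^{1,0}(\Lambda)$.
It follows that $\Pi^\cL$ acts trivially on $H^{1,0}(\Lambda)/\sum_\ell H^{1,0}(\Gamma_\ell)$.
Invariant forms come from $(A')^7$, so the spaces in the statement span.
Averaging over the groups $\Pi_\ell$ shows that the sum is direct.
\end{pf}

\begin{coro}\label{coro:wedge}
Let $\alpha,\beta\in H^{1,0}(\Lambda)$ be linearly independent and $G$-invariant.
Then $\alpha\wedge\beta$ is nonzero on $Z_C$ for general $C$.
\end{coro}

\begin{pf}
Suppose first that $\alpha\wedge\beta=0$ on $\Lambda$. Then $\alpha$ and $\beta$ do not both come from
$(A')^7$. Denote by $\alpha_\ell,\beta_\ell$ their components in $N_\ell$; we may assume that some
$\alpha_\ell\ne0$. For $\ell'\ne\ell$, the part of $\alpha\wedge\beta$ with average zero under both
$\Pi_\ell$ and $\Pi_{\ell'}$ vanishes. This says that
$$
\alpha_\ell\otimes\beta_{\ell'}=\beta_\ell\otimes\alpha_{\ell'}
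\quad\mbox{on }\Gamma_\ell\times\Gamma_{\ell'}.
$$
Choose a tangent vector $v$ of $\Gamma_\ell$ with $\alpha_\ell(v)\ne0$. Subtract a multiple of $\alpha$
from $\beta$ so that $\beta_\ell(v)=0$. Then $\beta_{\ell'}=0$ for all $\ell'\ne\ell$, and $\beta_\ell=0$
by $G$-invariance. So $\beta$ is a constant form, and $\alpha_\ell\wedge\beta=0$.
Hence $\beta\in\ell\otimes W$. A $G$-invariant element of $\ell\otimes W$ is zero, a contradiction.

So $\alpha$ and $\beta$ span a plane at a general point of $\Lambda$. This plane is not one of the $V_j$.
Otherwise invariance would give $V_j=V_{gj}$ for all $g\in G$, contrary to Lemma~\ref{lemm:ranks}.
By that lemma, Rado's theorem applies to the list consisting of $\C\alpha$, $\C\beta$ and all the $V_j$.
Thus $\alpha$, $\beta$ and the $\xi_j$ are independent at a general point of $\cZ$.
\end{pf}

\begin{lemm}\label{lemm:lefschetz}
For general $C$, the space $H^1(Z_C,\Q)$ is spanned by the images of $H^1(\Lambda,\Q)$ and of the
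$H^1(C_j,\Q)$, $j\in J$.
\end{lemm}

\begin{pf}
We use an argument of Franchetta type. The maps $(x_j,x_{j'})$ are submersions on $Z_C$, so two different
divisors $\Theta_{jj'}$ meet in codimension $\ge2$. Away from the other ones, $\Theta_{jj'}$ is open in a
product of projective bundles over an open subset of $\Lambda^0\times_{S_j}\Lambda^0$. This fiber product is
irreducible by Lemma~\ref{lemm:irreducible}, so $\Theta_{jj'}$ is irreducible.
We described the complement of these divisors in the proof of Lemma~\ref{lemm:Z}. It follows that the Picard
group of $\cZ\times_\cB\cZ$ is generated by the $\Theta_{jj'}$ and by classes from $\Lambda^0\times\Lambda^0$
and $\cB$.

Shrink $\cB$ and compactify $\cZ$ to a smooth projective family, with fibers $\bar Z_C$, which maps to a
smooth projective model of $\Lambda$ and to the $S_j$. Let $H\subset H^1(\bar Z_C,\Q)$ be the span of the
images in the statement. Boundary divisors in $\bar Z_C\times\bar Z_C$ are pulled back from the factors.
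Hence for every line bundle on the fiber square of the compactified family, the K\"unneth component of its
class in $H^1(\bar Z_C)\otimes H^1(\bar Z_C)$ lies in $H\otimes H$.

Now take a relatively ample line bundle on the relative Albanese variety, and pull it back by the map
$(z,z')\mapsto z-z'$. Its K\"unneth component is a nondegenerate tensor. So $H=H^1(\bar Z_C,\Q)$.
\end{pf}

\subsection{Maps to curves}

\begin{prop}\label{prop:nonfibered}
Let $(A,\omega)$ have dimension $2n\ge4$, and suppose that $\omega$ has two splittings with no common
constant plane. For very general $C$, the variety $X_C$ is lagrangian, nonfibered, and has irregularity
at least $kn$.
\end{prop}

\begin{pf}
It is lagrangian by Lemmas~\ref{lemm:lagrangian} and \ref{lemm:Z}. If it is fibered, there is a
$G$-invariant dominant map $f:Z_C\dashrightarrow C'$ to a curve of genus $\ge2$.
Consider the Hodge structure $f^*H^1(C',\Q)$.

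Suppose that it lies in the image of $H^1(\Lambda,\Q)$. Then it lifts to a Hodge substructure of
$H^1(\Lambda,\Q)^G$. This substructure has two independent holomorphic forms, and their wedge product
vanishes on $Z_C$. There are only countably many substructures, so Corollary~\ref{coro:wedge} excludes
this for very general $C$.

Write $H^1(C_j,\Q)=H^1(S_j,\Q)\oplus H_j$, where $H_j$ is the vanishing cohomology. The monodromy on $H_j$
is Zariski dense in the symplectic group (\cite{De}, Section 5), and curves attached to different orbits
vary independently. Hence, for very general $C$, the Hodge structure $H_j$ has only scalar endomorphisms.
It does not occur in $H^1(\Lambda,\Q)$, nor in the $H_{j'}$ of other orbits.
By Lemma~\ref{lemm:lefschetz} there are therefore an orbit $O\subset J$ and rational numbers $a_j$,
not all zero, such that
$$
\sum_{j\in O}a_j\,x_j^*\alpha\in f^*H^{1,0}(C')
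$$
for every holomorphic form $\alpha$ in the vanishing cohomology attached to $O$.

These forms $\alpha$ are the residues of sections of the adjoint system. So they take arbitrary values at
the points $x_j(z)$, $j\in O$, for any $z\in Z_C$. It follows that $dx_j\wedge df=0$ on $Z_C$ whenever
$a_j\ne0$. As $f$ is invariant, $dx_{gj}\wedge df=0$ for all $g\in G$. Choose $g$ with $gj\ne j$.
Then $(x_j,x_{gj})$ is not a submersion on $Z_C$, a contradiction. So $X_C$ is nonfibered.

Finally, resolve the $X_C$ simultaneously over an open subset of $\cB$. The curves can be made to pass
through the images of $k$ general points of $\Lambda$. Hence the $k$-th fiber power of this family dominates
$A^k$. Thus $T_C\cB$ maps onto the sum of the normal spaces of $X_C$ at $k$ general points. The form $\omega$
identifies these normal spaces with the cotangent spaces. Since $\omega$ vanishes on the fibers of the family,
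its contraction with a vector of $T_C\cB$ is a well-defined holomorphic 1-form on the resolution of $X_C$.
So our surjection factors through $H^{1,0}(X_C)$, which has dimension at least $kn$.
\end{pf}

\subsection{Powers of abelian surfaces}

\begin{thm}\label{thm:powers}
Let $(B,\omega_B)$ be any abelian surface with a symplectic form, let $n\ge2$, and let
$\omega=\sum a_i\,{\rm pr}_i^*\omega_B$ with $a_i\in\Q^*$. Then $(B^n,\omega)$ contains nonfibered lagrangian
subvarieties of arbitrarily large irregularity, on which no holomorphic 2-form of $B^n$ vanishes except the
multiples of $\omega$.
\end{thm}

\begin{pf}
Let $Q$ be the diagonal form with entries $a_i$. In Example~\ref{exam:powers}, take the standard basis and
its image under a general rational reflection of $Q$. All coordinates of the vectors of the second basis are
nonzero. Proposition~\ref{prop:nonfibered} applies, and only the last assertion remains.

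Let $\eta$ vanish on $X_C$ for a very general $C$. The kernel of restriction from $H^2(B^n,\Q)$ can take only
countably many values, so $\mu^*\eta$ vanishes on every $Z_C$. The tangent space of $Z_C$ is the set of
$v\in\C^7\otimes\C^n\otimes T_0B$ such that $dx_j(v)$ lies in the tangent line $l_j\subset T_0B$ of $C_j$,
for all $j$. By continuity, $\mu^*\eta$ vanishes on this space for every choice of lines $l_j$ which makes
the $m$ equations independent.

Fix $\ell\in\cL$, and let $e_1,\dots,e_n$ be the basis attached to it. For $\ell'\ne\ell$ take
$l_{(\ell',i)}=l_{\ell'}$ general and independent of $i$. Consider the twelve equations $\ell'(v)\in l_{\ell'}$
on $\C^7\otimes T_0B$. By Lemma~\ref{lemm:code} and Rado's theorem, they remain independent after adding either
the two equations $\ell(v)=0$ or the two equations $w_0(v)=0$. So their solutions form a plane which both $\ell$
and $w_0$ map isomorphically onto $T_0B$.

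Now vary the lines $l_{(\ell,i)}$. We find that $\eta$ vanishes on $\bigoplus_i e_i\otimes u_i$ for arbitrary
lines $u_i\subset T_0B$. Hence $\eta=Q'\otimes\omega_B$, where the complex quadratic form $Q'$ is diagonal in the
basis $e_i$. This holds for both bases. So both consist of eigenvectors of $Q^{-1}Q'$, which must be a scalar.
\end{pf}

\subsection{O'Grady sixfolds}

A {\em singular OG6-variety} $\bar Y$ is a K\"ahler locally trivial deformation of O'Grady's singular
symplectic sixfold. The blowup $Y$ of its singular locus is a hyperk\"ahler manifold. We denote by $\sigma$ the
symplectic form of $Y$ and by $q$ its Beauville--Bogomolov form. We need the following results.

\begin{enumerate}
\item[(a)] (\cite{FF}, Theorem 1.3 and Section 3.)
The singular locus of $\bar Y$ is $A_Y/\pm1$, where $A_Y$ is a complex torus of dimension 4. The exceptional
divisor $E\subset Y$ is generically a $\P^1$-bundle over it. There is an orthogonal decomposition
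$$
H^2(Y,\Z)=H^2(\bar Y,\Z)\oplus\Z e,\qquad [E]=2e,\quad q(e)=-2 .
$$
The space $H^2(\bar Y,\Q)$ has signature $(3,4)$, and restriction embeds it in $H^2(A_Y,\Q)$.
The tori $A_Y$ with $\bar Y$ projective are, up to isogeny, exactly the abelian fourfolds of Weil type with
discriminant 1.

\item[(b)] (\cite{MRS}; \cite{FF}, Section 4.)
If $\bar Y$ is projective, it is dominated by a smooth projective moduli space $M$ of stable sheaves on a
projective K3 surface $S$, through a rational map of degree 2.

\item[(c)] (\cite{OG}, \cite{Vo1}; in this generality \cite{SYZ}, Theorem 0.1.)
For each sheaf in this six-dimensional moduli space, $c_2$ is rationally equivalent to an effective cycle of
degree 3 plus a multiple of the Beauville--Voisin class.

\item[(d)] (\cite{Bo}; \cite{Ma}, Sections 5 and 6; \cite{MR}, Theorem 1.2.)
Let $Y$ be projective. Prime divisors of negative square are uniruled. The reflections in their classes are
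integral, and generate a reflection group $\cW$ whose fundamental chamber in the positive cone is the interior
of the movable cone. This chamber does not meet $\alpha^\perp$ if $\alpha\in\NS(Y)$ has square $-2$ and pairs
evenly with $H^2(Y,\Z)$. Consequently each such $\alpha^\perp$ is a wall, and the reflection in $\alpha$ lies in $\cW$.

\item[(e)] (\cite{MR}, Corollary 1.3.)
If $\NS(Y)$ contains a nonzero isotropic class, then a hyperk\"ahler birational model of $Y$ has a lagrangian
fibration over $\P^3$.

\item[(f)] (\cite{BL}; compare \cite{FF}, Section 3.)
The period map for marked locally trivial deformations of $\bar Y$ is a local isomorphism, and it is surjective
on each connected component. A deformation with a rational $(1,1)$-class of positive square is projective.
\end{enumerate}

The form $\sigma|_E$ has rank 4, so it descends to a symplectic form $\omega_Y$ on $A_Y$.

\begin{lemm}\label{lemm:realize}
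If $\omega$ is an extendable form on an abelian fourfold $A$, then $(A,\omega)$ is isogenous to $(A_Y,\omega_Y)$
for some projective $\bar Y$ and a suitable scaling of $\sigma$.
\end{lemm}

\begin{pf}
Start with any $\bar Y$, and regard $H=H^2(\bar Y,\Q)$ as a space of skew forms on $H_1(A_Y,\Q)$.
By (f), an open subset of the quadric $q=0$ in $H_\C$ consists of holomorphic 2-forms on nearby tori.
So all forms on this quadric have rank $\le4$. Their $6\times6$ Pfaffians vanish, and the full Pfaffian vanishes
to second order along the quadric. Hence the Pfaffian on $H$ is a constant times $q^2$. The constant is nonzero,
because $\re\omega_Y$ is nondegenerate. The $6\times 6$ Pfaffians are divisible by $q$, so $q(t)t^{-1}$ is linear
in $t$. Thus $H$ is a Clifford space of signature $(3,4)$.

By Lemma~\ref{lemm:conjugate} we can identify $H_1(A,\Q)$ with $H_1(A_Y,\Q)$ so that $L(\omega)\subset H$.
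Then $q(\omega)=0$, since $\omega$ has rank 4, and $q(\re\omega)>0$. By (f) we can deform $\bar Y$ until its period
is $\omega$. The new variety is projective, since $L(\omega)^\perp\subset H$ contains a vector of positive square.
The kernel of a symplectic form on $H_1\otimes\C$ determines the complex structure of a torus. So our identification
is an isomorphism of Hodge structures.
\end{pf}

From now on $\bar Y$ is projective. Consider smooth projective varieties equipped with a holomorphic 2-form.
Write $M_1\sim M_2$ if some smooth projective variety maps onto both, and the two pulled back forms agree up to a
nonzero constant. Taking components of fiber products, one sees that this is an equivalence relation.
For a subvariety of $Y$ we use a resolution and the pullback of $\sigma$. On a power of $S$ we use the sum of the
symplectic forms of the factors.

Call a prime divisor $D\subset Y$ {\em reducible to} $\Sigma$ if $D\sim\Sigma$ and $\dim\Sigma=4$.
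For example, $E$ is reducible to $A_Y$. Every uniruled divisor is reducible to some $\Sigma$, because holomorphic
2-forms on $\P^1\times\Sigma$ come from $\Sigma$.

\begin{lemm}\label{lemm:intersect}
Let $D_1$ and $D_2$ be reducible to $\Sigma_1$ and $\Sigma_2$. If $q(D_1,D_2)\ne0$, then $\Sigma_1\sim\Sigma_2$.
\end{lemm}

\begin{pf}
We may assume $D_1\ne D_2$. Up to a positive constant,
\begin{equation}\label{eq:BB}
q(D_1,D_2)=\int_{D_1\cdot D_2}\sigma^2\wedge\bar\sigma^2 .
\end{equation}
So $\sigma^2$ is nonzero on some component $R$ of $D_1\cap D_2$. Let $\tilde D_i$ realize the equivalence
$D_i\sim\Sigma_i$, and choose an irreducible subvariety of $\tilde D_i$ mapping onto $R$. The pullback of $\sigma^2$
to this subvariety is nonzero, so it also maps onto $\Sigma_i$. Thus $\Sigma_1\sim R\sim\Sigma_2$.
\end{pf}

\begin{lemm}\label{lemm:moving}
There is a prime divisor $D\subset Y$ with $q(D)\ge0$ which is reducible to $S^2$.
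\end{lemm}

\begin{pf}
First we recall why $M\sim S^3$ (see \cite{OG}, Proposition 1.3). The pairs consisting of a sheaf and a triple of
points as in (c) form a countable union of closed subvarieties of $M\times S^3$. One of them maps onto $M$.
By Mumford's theorem on zero-cycles, the 2-form induced on it by $c_2$ equals the pullback of the form on $S^3$.
The former is a nonzero multiple of the pullback of Mukai's symplectic form on $M$. It has rank 6, so our subvariety
maps onto $S^3$ as well.

By (b) we get $Y\sim S^3$. After taking hyperplane sections, this is realized by a sixfold $\tilde Y$. Take a general
point of $\tilde Y$ and a curve $C\subset S$ through its image in the first factor. The component through this point
of the preimage of $C\times S^2$ maps onto a prime divisor of $Y$, which is reducible to $S^2$. There are uncountably
many such divisors, so two distinct ones have the same class. This class has nonnegative square by (\ref{eq:BB}).
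\end{pf}

The divisor $D$ may be orthogonal to $E$. So we need more divisors reducible to $A_Y$.

\begin{lemm}\label{lemm:positive}
Let $N\subset\NS(Y)_\Q$ be the span of the prime divisors reducible to $A_Y$. Then $N$ contains a class of
positive square.
\end{lemm}

\begin{pf}
We have $e\in N$. By (d) and Lemma~\ref{lemm:intersect}, a prime divisor of negative square either lies in $N$
or is orthogonal to $N$. So $\cW$ preserves $N$. Choose $h\in\NS(Y)$ orthogonal to $e$, with $q(h)=2d>0$.

Suppose that $d$ is not a square. Take a solution of Pell's equation $x^2-4dy^2=1$ with $y\ne0$.
The class $\alpha=xe+2yh$ has square $-2$ and pairs evenly with $H^2(Y,\Z)$. By (d), its reflection lies in $\cW$.
This reflection sends $e$ to $e-2x\alpha$. Hence $\alpha\in N$, and so $h\in N$.

Suppose that $d$ is a square. If $\NS(Y)$ has rank $\ge3$, take a nonzero $u\in\NS(Y)$ orthogonal to $h$ and $e$.
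Then $q(u)<0$. For large $a$, the number $q(ah+u)/2=a^2d+q(u)/2$ is positive and not a square, and the previous case
applies.

We are left with $\NS(Y)_\Q=\langle h,e\rangle$ and $d$ a square. Then $h+\sqrt d\,e$ is isotropic. A hyperk\"ahler
birational model has the same prime divisors and the same form $q$. So by (e) we may assume that $Y$ has a lagrangian
fibration. The class of the fibration is isotropic, hence not orthogonal to $E$. By the Fujiki relation, $E$ dominates
the base.

We now use multiplication along the fibers, as was done for elliptic surfaces in \cite{BT}. The generic fiber is a torsor
under an abelian variety. For a suitable $a>1$ it has an \'etale self-map $\phi$ which induces multiplication by $a$.
On this fiber $\phi^{-1}(E)$ is reduced and numerically equivalent to $a^2E$. So it has a component different from $E$.
Let $E'\subset Y$ be its closure. The rational self-map $\phi$ of $Y$ multiplies $\sigma$ by a nonzero constant and maps
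$E'$ dominantly to $E$. Hence $E'$ is reducible to $A_Y$. By (\ref{eq:BB}) we have $q(E,E')\ge0>q(E)$, so the classes of
$E$ and $E'$ are independent. Thus $N=\NS(Y)_\Q$.
\end{pf}

\begin{prop}\label{prop:splitting}
We have $A_Y\sim S^2$. Moreover, $\omega_Y$ has two splittings with no common constant plane.
\end{prop}

\begin{pf}
By the Hodge index theorem, the divisor $D$ of Lemma~\ref{lemm:moving} is not orthogonal to any class of positive square
in $\NS(Y)_\Q$. By Lemma~\ref{lemm:positive}, it pairs nontrivially with a divisor reducible to $A_Y$.
So $A_Y\sim S^2$ by Lemma~\ref{lemm:intersect}. After taking hyperplane sections and scaling the form $\sigma_S$ of $S$,
we obtain a splitting
$$
\omega_Y=x_1^*\sigma_S+x_2^*\sigma_S,\qquad x_i:\Gamma\ra S .
$$
If it has no constant plane, we use it twice.

Otherwise both planes are constant, because the kernels of $dx_1$ and $dx_2$ are orthogonal complements for $\omega_Y$.
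The components of general fibers of $x_1$ and $x_2$ then map to translates of two complementary abelian surfaces.
Passing to finite covers of $A_Y$ and $\Gamma$, we get a product $B_1\times B_2$ with the form $\omega_1+\omega_2$,
where $x_i^*\sigma_S=\omega_i$ on $\Gamma$.

The image $R_i$ of $\Gamma$ in $B_i\times S$ is a surface. A component $R$ of $R_1\times_SR_2$ dominating $S$ is a surface
with dominant maps $v_i:R\ra B_i$ such that $v_1^*\omega_1=v_2^*\omega_2$. Let $u$ be the first projection of $B_1\times R$.
On the cover $(u,v_2):B_1\times R\ra B_1\times B_2$ we have
$$
u^*\omega_1+v_2^*\omega_2=\frac12(u+v_1)^*\omega_1+\frac12(u-v_1)^*\omega_1 .
$$
This is a second splitting, and neither of its planes comes from $B_1$ or from $B_2$.
\end{pf}

\subsection{Surfaces in abelian fourfolds}

\begin{thm}\label{thm:main}
For a complex abelian fourfold $A$ the following are equivalent:
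\begin{enumerate}
\item $A$ contains a nonfibered nonlinear surface which is lagrangian for some symplectic form;
\item $A$ is of Weil type with discriminant 1;
\item for some symplectic form, $A$ contains nonfibered lagrangian surfaces of arbitrarily large irregularity.
\end{enumerate}
\end{thm}

\begin{pf}
Assume (1). By Proposition~\ref{prop:necessary} and Lemma~\ref{lemm:extend}, $A$ carries an extendable form.
By Lemma~\ref{lemm:realize}, $A$ is isogenous to $A_Y$ for a projective $\bar Y$. So (2) holds by (a).

Assume (2). By (a) there is an isogeny $A_Y\ra A$ with $\bar Y$ projective. The form $\omega_Y$ descends to $A$, and the
splittings of Proposition~\ref{prop:splitting} are also splittings of the descended form. Now (3) follows from
Proposition~\ref{prop:nonfibered}, in which $k$ is arbitrary.

Finally, (3) implies (1), because a linear surface has irregularity 2.
\end{pf}

\begin{thm}\label{thm:pairs}
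Let $\omega$ be a symplectic form on an abelian fourfold $A$. If $(A,\omega)$ contains a nonfibered nonlinear lagrangian
surface, then $\omega$ is admissible. Conversely, if $\omega$ is admissible, then $(A,\omega)$ contains nonfibered lagrangian
surfaces of arbitrarily large irregularity, except possibly when all of the following hold:
$\dim L(\omega)=5$, the form $\omega$ is not extendable, and $\End(A)_\Q$ contains an indefinite quaternion division algebra
over $\Q$.
\end{thm}

\begin{pf}
The first assertion is Proposition~\ref{prop:necessary}. If $\omega$ is extendable, apply Lemma~\ref{lemm:realize} and
Propositions~\ref{prop:splitting} and \ref{prop:nonfibered}. If it is not, Lemma~\ref{lemm:extend} shows that either
Theorem~\ref{thm:powers} applies or we are in the excepted case.
\end{pf}

\begin{rem}
We do not know whether lagrangian surfaces exist for the excepted forms. By Lemma~\ref{lemm:extend} the same fourfolds
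carry other forms for which they do exist, so Theorem~\ref{thm:main} has no exceptions.
\end{rem}

\subsection{Fundamental groups}

Let $X\subset A$ be a nonfibered nonlinear lagrangian surface and $\pi_1$ the fundamental group of a resolution.
As observed in \cite{BT}, the rank of $[\pi_1,\pi_1]/[[\pi_1,\pi_1],\pi_1]$ is at least $\dim L(\omega)$.
For the generic examples of \cite{BT} this dimension is 5.

By Proposition~\ref{prop:necessary} and Lemma~\ref{lemm:extend}, we always have $\dim L(\omega)\le6$.
The value 6 is attained for every imaginary quadratic field. Indeed, $L(\omega_Y)$ is the transcendental part of
$H^2(\bar Y,\Q)$, which has dimension 6 for a very general polarized $\bar Y$.

\end{document}
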